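\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\hM}{\widehat M}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Exceptional minimal sets and stable manifolds]{Exceptional minimal sets of foliations of $\PP^n$ and stable manifolds far from characteristic directions}
\author{Claude}
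\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given $d\ge2$, we prove that in every sufficiently large dimension $n$ the Jouanolou foliation of degree $d$ on the complex projective space $\PP^n$ has a leaf whose closure contains no singular point, and that the same holds for all nearby foliations. This solves the minimal set problem for foliations by curves in high dimension. The number of exceptional minimal sets can be arbitrarily large. As an application, we obtain an open set of biholomorphisms tangent to the identity having stable manifolds that accumulate on no characteristic direction.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper, we construct holomorphic foliations by curves of $\PP^n$ with leaves that stay away from the singular set, and we attach to these leaves stable manifolds of local biholomorphisms.

Let us begin with the local problem. Consider a germ $F\in\Diff(\C^{n+1},0)$ of the form
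\begin{equation}\label{eq:germ}
F(z)=z+X(z)+O(\|z\|^{d+1}),
\end{equation}
where $X\neq0$ is a homogeneous polynomial vector field of degree $d\ge2$. The solutions of $X$ project to the leaves of a foliation by curves $\F_X$ of $\PP^n$, whose singular set is
$$\Sing(\F_X)=\{[z]\in\PP^n: X(z)\in\C z\}.$$
Every foliation by curves of degree $d$ is obtained in this way. The points of $\Sing(\F_X)$ are the \emph{characteristic directions} of $F$. An orbit of $F$ that converges to $0$ with a tangent is tangent to one of them, and each non-degenerate one supports stable manifolds (Hakim \cite{Hak}). L\'opez-Hernanz, Rib\'on, Sanz S\'anchez and Vivas \cite{LRSV} attached stable manifolds to every formal invariant curve of $F$ that is not pointwise fixed. The tangent of such a curve is again a characteristic direction. So both constructions start from a singular point of $\F_X$, and one would like to know whether the singular points govern the whole foliation. Does every leaf of $\F_X$ accumulate on $\Sing(\F_X)$?

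This is the minimal set problem, which goes back to Camacho, Lins Neto and Sad \cite{CLS}. A subset of $\PP^n\setminus\Sing(\F_X)$ is \emph{saturated} if it is a union of leaves. An \emph{exceptional minimal set} is a non-empty compact saturated subset of $\PP^n\setminus\Sing(\F_X)$ that is minimal for these properties. By Zorn's lemma, such a set exists if and only if the closure of some leaf contains no singular point. It is never a compact leaf (Remark~\ref{rk:compact}). To our knowledge, no example was known in any dimension.

Given a permutation $\sigma$ of $\{0,\dots,n\}$, put
$$J_\sigma=\sum_{i=0}^n z_i^d\,\frac{\partial}{\partial z_{\sigma(i)}}.$$
The associated foliation has degree $d$ and finitely many singular points. When $\sigma$ is a cycle of length $n+1$, it is the \emph{Jouanolou foliation} \cite{Jou,LS}. Our main result is the following.

\begin{Theorem}\label{th:main}
For every $d\ge2$ there exists $r\in\N$ with the following property. Assume that $\sigma$ has $k\geq1$ cycles of length at least $r$. Then, for every homogeneous vector field $X$ of degree $d$ sufficiently close to $J_\sigma$, the foliation $\F_X$ has at least $k$ pairwise disjoint exceptional minimal sets.

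In particular, if $n\ge r-1$, the Jouanolou foliation of degree $d$ on $\PP^n$ and all nearby foliations have an exceptional minimal set.
\end{Theorem}

Forn\ae ss and Sibony \cite{FS} proved that a foliation of $\PP^2$ with only hyperbolic singularities and no invariant algebraic curve has a unique directed positive harmonic current of mass one. This does not extend to high dimension.

\begin{Corollary}\label{cor:currents}
Given $d\ge2$, $k\ge1$ and $n\ge kr-1$, there is a foliation of degree $d$ on $\PP^n$, with only hyperbolic singularities and no invariant algebraic curve, that carries $k$ directed positive harmonic currents of mass one with pairwise disjoint supports.
\end{Corollary}

We now return to biholomorphisms. As in \cite{LRSV}, a \emph{stable manifold} of $F$ is a locally closed complex submanifold $B$ such that $F(B)\subset B$ and every orbit in $B$ converges to $0$.

\begin{Theorem}\label{th:stable}
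Let $X$ be as in Theorem~\ref{th:main}. There is a compact saturated set $M\subset\PP^n\setminus\Sing(\F_X)$ such that every germ $F$ of the form \eqref{eq:germ} has a stable manifold $B\subset\C^{n+1}\setminus\{0\}$, biholomorphic to a disc, for which all the limit points of $[z]$, as $z\in B$ tends to $0$, belong to $M$. In particular, no orbit in $B$ has a tangent or is asymptotic to a formal curve.
\end{Theorem}

Convergent orbits without a tangent were already known in $\C^2$ (see Abate and Tovena \cite{AT}). In that case, however, the closure of the leaf over which they move contains the characteristic directions.

Let us compare Theorem~\ref{th:main} with earlier work. General properties of a hypothetical exceptional minimal set were established in \cite{CLS} and by Bonatti, Langevin and Moussu \cite{BLM}. Lins Neto \cite{Lin} proved that foliations of \emph{codimension} one on $\PP^n$, $n\ge3$, have none. Loray and Rebelo \cite{LR} found open sets of foliations by curves of $\PP^n$ all of whose leaves are dense. For the planar Jouanolou foliations of low degree, Camacho and de Figueiredo \cite{CF} excluded exceptional minimal sets with the help of a computer, and Alvarez and Deroin \cite{AD} proved structural stability in degree two. Compact laminations by Riemann surfaces do embed in projective spaces (see \cite{Ghy,Der}), but those constructions do not make them tangent to an algebraic foliation. Our proof requires $n$ to be large. We have not computed $r$, and the method gives no information on $\PP^2$.

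\medskip

The proof is organized as follows. Along a long cycle of $\sigma$, the vector field $J_\sigma$ looks like the infinite chain of equations $z_{j+1}'=z_j^d$, $j\in\Z$. In Section~\ref{sec:chain} we write down solutions of this chain that are defined on a half-plane and blow up along its whole boundary. They are built on the solenoid of $\zeta\mapsto\zeta^d$, as is Sullivan's lamination (see \cite{Ghy}). The key estimate, Proposition~\ref{pro:linear}, says that these solutions attract their neighbors as the boundary is approached. Since only a finite time is needed to gain a definite contraction, the estimate survives when the chain is closed into a long ring. In Section~\ref{sec:trap} we obtain in this way a trapping region for the gradient flow of the norm along the leaves, a flow that also plays a central role in \cite{AD}. In Section~\ref{sec:minimal} we show that the attractor is saturated, which gives Theorem~\ref{th:main} and Corollary~\ref{cor:currents}. Theorem~\ref{th:stable} is proved in Section~\ref{sec:stable}.

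Throughout the paper, $d\ge2$ is fixed and $w=1/(d-1)$. Hermitian products are linear in the first variable. The letter $C$ denotes positive constants depending only on $d$.

\section{An infinite chain of equations}\label{sec:chain}

In this section we study the holomorphic vector field $P$ on $H=\ell^2(\Z)$ defined by
$$P(z)_{j+1}=z_j^d,\qquad j\in\Z.$$
Note that $\|P(z)\|\le\|z\|^d$.

\subsection{Solutions on a half-plane}
Consider $\lambda\in[1,d]$ and a sequence $(\zeta_j)_{j\in\Z}$ with $|\zeta_j|=1$ and $\zeta_{j+1}=\zeta_j^d$. Put $\mu_j=\lambda d^j$, $\beta=d^{w(w+1)}$ and
\begin{equation}\label{eq:model}
v_j(t)=\beta\,\mu_j^w\,\zeta_j\,e^{\mu_j(t-1)},\qquad \Real t<1.
\end{equation}
Since $wd=w+1$ and $\beta^{d-1}=d^{w+1}$, we have
\begin{equation}\label{eq:modelode}
v_{j+1}'=\mu_{j+1}v_{j+1}=v_j^d .
\end{equation}
The terms $v_j(t)$ decay geometrically as $j\to\pm\infty$, uniformly in $(\lambda,\zeta)$ and locally uniformly in $t$. Thus $v=(v_j)$ is an $H$-valued solution of $P$ that depends continuously on the parameters. The parameters range over a compact space. We denote by $\V$ the family of all these solutions.

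\begin{lemma}\label{lem:model}
Let $v\in\V$ and $y=1-\Real t>0$.
\begin{enumerate}[(i)]
\item If $l\in\Z$ satisfies $\lambda d^ly\in[1,d]$, there is $v^*\in\V$ such that $v_{j+l}(t)=y^{-w}v_j^*(0)$ for all $j$. In particular, $C^{-1}y^{-w}\le\|v(t)\|\le Cy^{-w}$.
\item The vectors $v(t)$ and $v'(t)$ are linearly independent. Moreover,
$$\langle v',v\rangle>0,\qquad \langle v'',v\rangle=\|v'\|^2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take the parameters $\lambda^*=\lambda d^ly$ and $\zeta_j^*=\zeta_{j+l}e^{i\mu_{j+l}\Imag t}$. Part (ii) holds because $v_j'=\mu_jv_j$, the numbers $\mu_j$ are positive and distinct, and no $v_j$ vanishes.
\end{proof}

\subsection{Linear stability}
The plane spanned by $v(t)$ and $v'(t)$ is tangent to the cone over the solution. We show that, modulo this plane, perturbations grow at most like a power of $\log(1/y)$, whereas $\|v\|$ grows like $y^{-w}$.

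\begin{proposition}\label{pro:linear}
Let $v\in\V$ and let $\xi$ be an $H$-valued solution of $\xi'=DP(v)\xi$. For every real $t\in[0,1)$, with $y=1-t$, we have
$$\dist\bigl(\xi(t),\,\C v(t)+\C v'(t)\bigr)\le C\Bigl(1+\log\frac1y\Bigr)^2\|\xi(0)\|.$$
\end{proposition}

\begin{proof}
Write $\xi_j=\mu_jv_ja_j$. By \eqref{eq:modelode}, the equation $\xi_{j+1}'=d\,v_j^{d-1}\xi_j$ becomes
$$a_j'=\mu_j(a_{j-1}-a_j).$$
This system has constant coefficients, so $b_j=a_j''$ satisfies
\begin{equation}\label{eq:b}
b_j=\mu_j(a_{j-1}'-a_j'),\qquad b_j'=\mu_j(b_{j-1}-b_j).
\end{equation}
Put $\gamma_j=\mu_j^{w-1}e^{-\mu_jy}b_j$. We have $|b_j|\le C\mu_j^2(|a_j|+|a_{j-1}|+|a_{j-2}|)$ and $|\xi_j|=\beta\mu_j^{w+1}e^{-\mu_jy}|a_j|$. Hence
\begin{equation}\label{eq:gammaxi}
\|\gamma(t)\|\le C\|\xi(t)\|.
\end{equation}
We first bound the growth of $\gamma$, and then recover $\xi$ from $\gamma$ modulo $v$ and $v'$.

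\smallskip
\emph{Step 1: growth of $\gamma$.} By \eqref{eq:b},
$$\gamma_j'=d^{w-1}k_j\,\gamma_{j-1},\qquad k_j(t)=\mu_je^{-(\mu_j-\mu_{j-1})(1-t)},$$
where $d^{w-1}\le1$. Define $q_{ii}=1$ and $q_{ij}(t)=\int_0^tk_j(s)q_{i,j-1}(s)\,ds$ for $j>i$. Extending the integral to $-\infty$, or using that $k_{i+1}$ is increasing and $t\le1$, we get
$$q_{i,i+1}(t)\le\min(2,\mu_{i+1})\,e^{-(\mu_{i+1}-\mu_i)y}.$$
Moreover,
$$\int_{-\infty}^tk_j(s)\,e^{-(\mu_{j-1}-\mu_i)(1-s)}\,ds=\frac{e^{-(\mu_j-\mu_i)y}}{1-d^{\,i-j}}.$$
The product $\prod_{p\ge1}(1-d^{-p})^{-1}$ converges, and $\mu_j-\mu_i\ge\mu_j/2$ for $j>i$. By induction on $j$ we obtain
$$q_{ij}(t)\le C\min(1,\mu_i)\,e^{-\mu_jy/2},\qquad j>i.$$
Now iterate the integral equation for $\gamma_j$. After $p$ iterations the remainder is at most $q_{j-p,j}(t)\sup_{[0,t]}\|\gamma\|$, which tends to $0$. Therefore
$$|\gamma_j(t)|\le|\gamma_j(0)|+C\|\gamma(0)\|\,e^{-\mu_jy/2}\sum_{i<j}\min(1,\mu_i).$$
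The last sum is at most $Cd^j$ for $j\le0$ and at most $C(j+1)$ for $j>0$. Since $\sum_{j>0}(j+1)e^{-\mu_jy/2}\le C(1+\log(1/y))^2$, we deduce from \eqref{eq:gammaxi} that
\begin{equation}\label{eq:gamma}
\|\gamma(t)\|\le C\Bigl(1+\log\frac1y\Bigr)^2\|\xi(0)\|.
\end{equation}

\smallskip
\emph{Step 2: reconstruction of $\xi$.} Fix $t$ and choose $N\in\Z$ with $1\le\mu_Ny<d$. Take $A,B\in\C$ such that
$$\tilde a_j=a_j-A-B/\mu_j$$
vanishes for $j=N-1$ and $j=N$. The vector $\tilde\xi=\xi-Av'-Bv$ has coordinates $\mu_jv_j\tilde a_j$. Put $h_j=\mu_j(\tilde a_{j-1}-\tilde a_j)=a_j'-(d-1)B$. Then
$$\tilde a_N=h_N=0,\qquad \tilde a_{j-1}-\tilde a_j=h_j/\mu_j,\qquad h_{j-1}-h_j=b_j/\mu_j .$$
Summing twice from the index $N$, we find
$$|\tilde a_j|\le\frac{C}{\mu_j}\sum_{j<i\le N}\frac{|b_i|}{\mu_i}\quad(j\le N),\qquad
|\tilde a_j|\le C\sum_{N<i\le j}\frac{|b_i|}{\mu_i^2}\quad(j>N).$$
Substitute $|b_i|=\mu_i^{1-w}e^{\mu_iy}|\gamma_i|$. We have $\mu_iy<d$ for $i\le N$, and $(\mu_j-\mu_i)y\ge d^{\,j-i}-1$ for $N<i\le j$. This gives
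\begin{align*}
|\tilde\xi_j|&\le C\sum_{p\ge1}d^{-pw}|\gamma_{j+p}| &&\text{if }j\le N,\\
|\tilde\xi_j|&\le C\sum_{p\ge0}d^{\,p(w+1)}e^{-d^p}|\gamma_{j-p}| &&\text{if }j>N.
\end{align*}
Both expressions are convolutions of $|\gamma|$ with summable sequences. Thus $\|\tilde\xi\|\le C\|\gamma(t)\|$, and we conclude by \eqref{eq:gamma}.
\end{proof}

\section{A trapping region}\label{sec:trap}

In this section we transfer Proposition~\ref{pro:linear} to finite dimension. In view of Theorem~\ref{th:stable}, we allow vector fields that are not homogeneous.

\subsection{The radial flow}
Let $Z$ be a holomorphic vector field on an open subset of $\C^{n+1}$ or of $H$. For $z\ne0$ put
$$g(z)=\frac{\langle Z(z),z\rangle}{\|z\|^2}.$$
Where $g\ne0$, define
$$Y=\frac Zg,\qquad
\kappa(z)=\frac{\|Z(z)\|^2}{\|z\|^2|g(z)|^2}-\Real\frac{\langle DZ(z)Z(z),z\rangle}{\|z\|^2g(z)^2}.$$
We regard $Y$ and $iY$ as real vector fields, and denote by $\Phi^s$ the flow of $Y$. If $z(t)$ is a solution of $Z$ in complex time, then
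\begin{equation}\label{eq:time}
\Phi^s(z(0))=z(t(s)),\qquad\text{where}\quad \dot t=1/g(z(t)),\quad t(0)=0.
\end{equation}
Since $\langle Y(z),z\rangle=\|z\|^2$, we have $\|\Phi^s(z)\|=e^s\|z\|$, and $iY$ is tangent to the spheres centered at $0$.

\begin{lemma}\label{lem:kappa}
Assume that $\theta_0Z(z)$, with $\theta_0\in\C^*$, is tangent to the sphere through $z$. Then its image by $D\Phi^s$ has the form $\theta(s)Z(\Phi^s(z))$, and
$$\frac{d}{ds}\log|\theta(s)|=\kappa(\Phi^s(z)).$$
\end{lemma}

\begin{proof}
Put $G(t)=g(z(t))$. By \eqref{eq:time}, the image has the stated form, with
$$\dot\theta=-\frac{\theta\,\partial_tG+\bar\theta\,\partial_{\bar t}G}{G^2}.$$
As $\Phi^s$ permutes the spheres, $\theta G$ remains purely imaginary, so $\bar\theta/\theta=-G/\overline G$. It remains to substitute
\begin{equation}\label{eq:dG}
\partial_tG=\frac{\langle z'',z\rangle}{\|z\|^2}-G^2,\qquad
\partial_{\bar t}G=\frac{\|z'\|^2}{\|z\|^2}-|G|^2
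\end{equation}
and to take the real part of $\dot\theta/\theta$.
\end{proof}

For $Z=P$ we write $g_P$ and $\kappa_P$. Lemma~\ref{lem:model} shows that $g_P>0$ and $\kappa_P=0$ along every $v\in\V$. By compactness, we can fix $c_0>0$ such that
\begin{equation}\label{eq:c0}
g_P(v(0))\ge2c_0\max\bigl(1,\|v(0)\|^{d-1}\bigr)\qquad\text{for all }v\in\V.
\end{equation}

\subsection{Closing the chain}
Let $m\in\N$, and fix a cycle of $\sigma$ of length at least $2m+1$. Given an index $i$ in this cycle and $v\in\V$, let $v^{[i]}\in\C^{n+1}$ be the vector whose coordinate of index $\sigma^j(i)$ is $v_j(0)$, for $|j|\le m$, and whose other coordinates vanish. Let $K$ be the union of all the lines $\C v^{[i]}$. It is a closed cone. We put
$$\Delta(z)=\frac{\dist(z,K)}{\|z\|},\qquad z\ne0.$$

We say that $Z$ is \emph{$\eta$-close to $J_\sigma$} in the ball $B_\rho=\{\|z\|<\rho\}$, with $0<\rho\le\infty$, if it is holomorphic there and $\|Z(z)-J_\sigma(z)\|\le\eta\|z\|^d$.

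\begin{proposition}\label{pro:trap}
There exist $m\in\N$, $S>0$, $\Lambda>1$ and $0<\delta<\min(1/2,c_0)$, depending only on $d$, with the following property. Let $Z$ be $\delta^2$-close to $J_\sigma$ in $B_\rho$ and put $\rho_0=\rho/\Lambda$. If $0<\|z\|\le\rho_0$ and $\Delta(z)\le\delta$, then:
\begin{enumerate}[(i)]
\item $Z(z)\notin\C z$, $|\kappa(z)|\le1/2$ and
$$c_0\|z\|^{d-1}\le|g(z)|\le\frac{\|Z(z)\|}{\|z\|}\le2\|z\|^{d-1}.$$
\item $\Phi^s(z)$ is defined for $0\le s\le S$, and $\Delta(\Phi^S(z))\le\delta/2$. If $z\in K$, then $\Delta(\Phi^s(z))\le\delta$ for all $0\le s\le S$.
\item The solution of $Z$ with initial value $z$ is defined, and has norm at most $\Lambda\|z\|$, on the set
$$\{t\in\C:\ |g(z)t|\le2/c_0,\ \Real(g(z)t)\le c_0\}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
The constants are chosen in the order $S$, $\Lambda$, $\delta$, $m$. We leave $S$ free for the moment.

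Given $v\in\V$, let $t_0(s)\in[0,1)$ be the solution of $\dot t=1/g_P(v(t))$ with $t_0(0)=0$, and put $t_*=t_0(S)$. Since $\|v(t_0(s))\|=e^s\|v(0)\|$, Lemma~\ref{lem:model} gives
\begin{equation}\label{eq:tstar}
1-t_*\ge C^{-1}e^{-(d-1)S}.
\end{equation}
Fix $0<y_0\le1/4$ such that $t_*\le1-2y_0$ for every $v\in\V$, and consider the compact convex set
$$Q=\{t\in\C:\ |t|\le2+2/c_0^2,\ \Real t\le1-y_0\}.$$
Take $\Lambda$ such that $\|v(t)\|\le\Lambda\|v(0)\|/4$ for all $v\in\V$ and $t\in Q$. In what follows, the constants implicit in $O(\cdot)$ may depend on $d$ and $S$. They do not depend on $\delta$, $m$, $n$, $\sigma$ or $Z$.

Let $l_0$ bound the absolute values of the integers $l$ of Lemma~\ref{lem:model}(i) for $t\in Q$. Given $\delta$, we choose $m>l_0$ such that
\begin{equation}\label{eq:tails}
\sum_{|j|\ge m-l_0}|v_j(t)|^2\le\delta^4\qquad\text{for all }v\in\V,\ t\in Q.
\end{equation}

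\smallskip
\emph{Step 1: normalization.} For $\alpha\in\C^*$, the vector field $Z_\alpha(z)=\alpha^{-d}Z(\alpha z)$ is $\delta^2$-close to $J_\sigma$ in $B_{\rho/|\alpha|}$. The homothety $z\mapsto\alpha z$ conjugates the radial flows of $Z_\alpha$ and $Z$, and the three statements are invariant under this change. So we may assume that a point of $K$ nearest to $z$ is $v^{[i]}$.

Identify $\C^{n+1}$ isometrically with a coordinate subspace of $H$, by an injection of $\{0,\dots,n\}$ into $\Z$ that sends $\sigma^j(i)$ to $j$ for $|j|\le m$. By \eqref{eq:tails},
\begin{equation}\label{eq:initial}
\|z-v(0)\|\le C\delta,\qquad\text{and}\qquad\|z-v(0)\|\le\delta^2\ \text{ if }z\in K.
\end{equation}
We also have
\begin{equation}\label{eq:nearK}
\dist(v(t),K)=O(\delta^2)\qquad\text{for }t\in Q.
\end{equation}
Indeed, take $l$ and $v^*$ as in Lemma~\ref{lem:model}(i). The vectors $v(t)$ and $y^{-w}(v^*)^{[\sigma^l(i)]}\in K$ have the same coordinates at the indices $j+l$ with $|j|\le m-l_0$. The remaining part of each of them has norm at most $y^{-w}\delta^2$, by \eqref{eq:tails} applied to $v^*(0)$.

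\smallskip
\emph{Step 2: comparison of solutions.} For $x\in\C^{n+1}$, write $x=x^{\rm in}+x^{\rm out}$, where $x^{\rm in}$ consists of the coordinates of index $-m\le j<m$. The maps $J_\sigma$ and $P$ are additive on vectors with disjoint supports, and they agree on $x^{\rm in}$. Hence $\|J_\sigma(x)-P(x)\|\le2\|x^{\rm out}\|^d$. If $t\in Q$, $x\in B_\rho$ and $\|x-v(t)\|\le1/2$, then \eqref{eq:tails} yields
$$Z(x)=P(x)+O\bigl(\|x-v(t)\|^2+\delta^2\bigr).$$
Let $z(t)$ be the solution of $Z$ with $z(0)=z$. As long as $u=z(t)-v(t)$ is small, it satisfies
$$u'=DP(v)u+O(\|u\|^2+\delta^2).$$
Apply Gronwall's lemma along the segments issuing from $0$. For $\delta$ small, $z(t)$ is defined on $Q$, has norm at most $\Lambda\|z\|/2<\rho$, and
\begin{equation}\label{eq:compare}
z(t)=v(t)+\xi(t)+O(\delta^2).
\end{equation}
Here $\xi$ is the solution of $\xi'=DP(v)\xi$ with $\xi(0)=z-v(0)$. By \eqref{eq:initial}, $\xi$ and $\xi'$ are $O(\delta)$ on $Q$.

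\smallskip
\emph{Step 3: proof of (i) and (iii).} By \eqref{eq:compare} and Cauchy's estimates, the vectors $z$, $Z(z)$ and $DZ(z)Z(z)$ are at distance $O(\delta)$ from $v(0)$, $v'(0)$ and $v''(0)$, respectively. For $\delta$ small, (i) follows from Lemma~\ref{lem:model}(ii), from \eqref{eq:c0} and from the compactness of $\V$. The last inequality in (i) holds because $\|J_\sigma(z)\|\le\|z\|^d$. Moreover, $g(z)=g_P(v(0))+O(\delta)$ and $g_P(v(0))\geq2c_0$. So the set in (iii) is contained in $Q$ for $\delta$ small, which proves (iii).

\smallskip
\emph{Step 4: proof of (ii).} On $Q$ we have $g(z(t))=g_P(v(t))+O(\delta)$. By Gronwall's lemma, the function $t(s)$ of \eqref{eq:time} is defined for $0\le s\le S$, takes values in $Q$ and satisfies $t(s)=t_0(s)+O(\delta)$.

If $z\in K$, then $\xi=O(\delta^2)$ by \eqref{eq:initial}. So \eqref{eq:nearK} and \eqref{eq:compare} give $\Delta(\Phi^s(z))=O(\delta^2)$, which proves the second assertion.

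In general, \eqref{eq:compare} gives
$$\Phi^S(z)=v(t_*)+(t(S)-t_*)\,v'(t_*)+\xi(t_*)+O(\delta^2).$$
By Proposition~\ref{pro:linear}, \eqref{eq:tstar} and \eqref{eq:initial}, the vector $\xi(t_*)$ is the sum of an element of $\C v(t_*)+\C v'(t_*)$ and a vector $\tilde\xi$ with
$$\|\tilde\xi\|\le C(1+S)^2\delta.$$
We stress that this constant $C$ does not depend on $S$. The vectors $v(t_*)$ and $v'(t_*)$ are linearly independent, uniformly in $v\in\V$. Hence there are complex numbers $A,B=O(\delta)$ such that
\begin{align*}
\Phi^S(z)&=v(t_*)+Av'(t_*)+Bv(t_*)+\tilde\xi+O(\delta^2)\\
&=(1+B)\,v(t_*+A)+\tilde\xi+O(\delta^2).
\end{align*}
We have $t_*+A\in Q$ and $\|\Phi^S(z)\|=e^S\|z\|\ge C^{-1}e^S$. Using \eqref{eq:nearK}, we conclude that
$$\Delta(\Phi^S(z))\le C(1+S)^2e^{-S}\delta+O(\delta^2).$$
Choose $S$ such that $C(1+S)^2e^{-S}\le1/4$, and then $\delta$ small enough.
\end{proof}

\section{Existence of exceptional minimal sets}\label{sec:minimal}

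From now on, the constants are those of Proposition~\ref{pro:trap}, and we set $r=2m+1$. Let $Z$ be $\delta^2$-close to $J_\sigma$ in $B_\rho$, and put
$$U=\{z\in\C^{n+1}:\ 0<\|z\|\le\rho_0,\ \Delta(z)\le\delta\}.$$
We define the attractor $\hM(Z)$ as the set of points $z\in U$ such that $\Phi^{-s}(z)$ is defined and belongs to $U$ for all $s\ge0$. The vector field $Y$ is smooth in a neighborhood of $U$, so $\hM(Z)$ is closed in $\overline{B}_{\rho_0}\setminus\{0\}$.

\begin{proposition}\label{pro:attractor}
The set $\hM(Z)$ has the following properties.
\begin{enumerate}[(i)]
\item For every $0<\varepsilon<\rho_0$, it contains a point $z$ with $\|z\|=\varepsilon$ and $g(z)<0$.
\item Let $z(t)$ be a solution of $Z$, defined on a connected open subset of $\C$, with values in $B_{\rho_0}$. If it meets $\hM(Z)$, then it is contained in $\hM(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
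(i) Take $s>0$ and $z^*\in K$ of norm $\varepsilon e^{-s}$. By Proposition~\ref{pro:trap}(ii), the forward orbit of each point $e^{i\vartheta}z^*$ stays in $U$ until its norm reaches $\rho_0$. Indeed, the second assertion there covers the times in $[0,S]$, and the first one lets us pass from any time $s'$ to $s'+S$.

On the loop $\vartheta\mapsto e^{i\vartheta}z^*$, the function $g$ differs from the corresponding function for $J_\sigma$ by at most $\delta^2\|z^*\|^{d-1}<|g|$. By homogeneity of $J_\sigma$, it has winding number $d-1\ne0$. Since $g$ does not vanish on $U$, the same holds on the image of the loop by $\Phi^s$. This image therefore contains a point $z_s$ with $g(z_s)<0$. The point $z_s$ has norm $\varepsilon$, and its backward orbit stays in $U$ for a time $s$. Any limit point of $z_s$ as $s\to\infty$ has the required properties.

(ii) Let $z\in\hM(Z)\cap B_{\rho_0}$. Its backward orbit lies in $\hM(Z)$ by definition. Writing $\Phi^s(z)=\Phi^S(\Phi^{s-S}(z))$, we see that $\Delta(\Phi^s(z))\le\delta/2$ for all $s\le S$. Hence $\Phi^s(z)\in\hM(Z)$ for small $s>0$ as well.

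Let us show that $\hM(Z)$ is also invariant by $iY$. Put $a=c_0\delta/8$, and let $\chi:[-a,a]\to\C^{n+1}$ be the trajectory of $iY$ with $\chi(0)=z$. By Proposition~\ref{pro:trap}(i), its speed is at most $2\|z\|/c_0$ while it stays in $U$. On a sphere of radius $R$, the function $\Delta$ is Lipschitz with constant $1/R$. So $\chi$ is well defined and $\Delta\le3\delta/4$ along it.

Suppose that the curves $\chi_{s'}=\Phi^{-s'}\circ\chi$ are defined and contained in $U$ for $0\le s'\le s$. The curve $\chi_s$ lies on the sphere of radius $e^{-s}\|z\|$. By Lemma~\ref{lem:kappa}, its velocity is $\theta Z(\chi_s)$, where
$$|\theta|\le\frac{e^{s/2}}{c_0\|z\|^{d-1}},$$
because $|\kappa|\le1/2$ in $U$. Therefore
$$\frac{\|\chi_s'\|}{\|\chi_s\|}\le2|\theta|\,\|\chi_s\|^{d-1}\le\frac2{c_0}\,e^{s/2-(d-1)s}\le\frac2{c_0}.$$
Since $\Delta(\chi_s(0))\le\delta/2$, we obtain $\Delta\le3\delta/4$ along $\chi_s$. By continuation, $\chi_s$ is contained in $U$ for every $s\ge0$. This means that $\chi$ is contained in $\hM(Z)$.

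The vector fields $Y$ and $iY$ span the complex line $\C Z$ over $\R$. Consequently, the set of times $t$ with $z(t)\in\hM(Z)$ is open. It is also closed, since a non-zero solution never reaches the singular point $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix a cycle of $\sigma$ of length at least $r$. Let $X$ be homogeneous of degree $d$ and $(\delta^2/2)$-close to $J_\sigma$ in $\C^{n+1}$. We take $\rho=\rho_0=\infty$. For every $\alpha\in\C^*$ we have $Y(\alpha z)=\alpha Y(z)$ and $\Delta(\alpha z)=\Delta(z)$. So $\hM(X)$ is a closed cone in $\C^{n+1}\setminus\{0\}$.

Its projection $M\subset\PP^n$ is compact. It is disjoint from $\Sing(\F_X)$ by Proposition~\ref{pro:trap}(i), and it is non-empty and saturated by Proposition~\ref{pro:attractor}. By Zorn's lemma, it contains an exceptional minimal set.

The cones $K$ associated to different cycles lie in orthogonal coordinate subspaces. Since $\delta<1/2$, the corresponding sets $\{\Delta\le\delta\}$ are disjoint. Thus $k$ cycles give $k$ disjoint exceptional minimal sets.

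Finally, the linear map that sends $X$ to the induced section of $T\PP^n\otimes\mathcal O(d-1)$ is surjective, hence open. So the result covers a neighborhood of $\F_{J_\sigma}$ in the space of foliations of degree $d$.
\end{proof}

\begin{remark}\label{rk:compact}
No leaf of $\F_X$ is compact. Indeed, the form $g(z(t))\,dt$ does not change when a solution $z(t)$ is replaced by $\alpha z(\alpha^{d-1}t)$. So it defines a $1$-form on each leaf. By \eqref{eq:dG}, its differential is a positive multiple of $d\bar t\wedge dt$, which is incompatible with Stokes' formula on a compact leaf.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:currents}]
Choose $\sigma$ with $k$ cycles of length at least $r$. Foliations with only hyperbolic singularities and no invariant algebraic curve are dense among those of degree $d$ (Lins Neto and Soares \cite{LS}). So Theorem~\ref{th:main} applies to one of them. Every compact lamination by Riemann surfaces supports a non-zero directed positive harmonic current (Garnett \cite{Gar}, Berndtsson and Sibony \cite{BS}). Apply this to each of the $k$ minimal sets.
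\end{proof}

\section{Existence of stable manifolds}\label{sec:stable}

This section contains the proof of Theorem~\ref{th:stable}. Let $X$ and $M$ be as in the proof of Theorem~\ref{th:main}. We first treat time-one maps of vector fields, by recentering maximal discs in the manner of Brody's reparametrization lemma. We then pass to general germs with the Schauder--Tychonoff theorem, which is also the tool used in \cite{LRSV}.

\subsection{Solutions that converge to the origin}

\begin{proposition}\label{pro:halfplane}
Let $Z=X+O(\|z\|^{d+1})$ be a germ of holomorphic vector field. There exist $\omega\in\C$, with $|\omega|=1$ and $\Real\omega\ge c_0^2/2$, and a solution $\varphi$ of $Z$ on the half-plane
$$\Pi=\{t\in\C:\ \ell(t)>0\},\qquad \ell(t)=\Real(\bar\omega t),$$
such that, for some $c>0$,
\begin{equation}\label{eq:decay}
c\,(1+|t|)^{-w}\le\|\varphi(t)\|\le(c_0\ell(t))^{-w}.
\end{equation}
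Moreover, all the limit points of $[\varphi(t)]$ as $\ell(t)\to\infty$ belong to $M$.
\end{proposition}

\begin{proof}
Take $\rho<\infty$ so small that $Z$ is $\delta^2$-close to $J_\sigma$ in $B_\rho$. Suppose that a solution $z(t)$ is defined on the disc $|t|<R$, with values in $B_{\rho_0}$, and that $z=z(0)\in\hM(Z)$. We claim that
\begin{equation}\label{eq:radius}
R\le\frac1{c_0\|z\|^{d-1}}\le\frac2{c_0|g(z)|}.
\end{equation}
While the path $t(s)$ of \eqref{eq:time} stays in the disc, the point $\Phi^s(z)$ belongs to $\hM(Z)$, and so $|\dot t|\le c_0^{-1}\|z\|^{1-d}e^{-(d-1)s}$. The path must leave the disc, because $\|\Phi^s(z)\|=e^s\|z\|$. This proves the claim.

By Proposition~\ref{pro:attractor}(i), there are points $z_\nu\in\hM(Z)$ tending to $0$ with $g(z_\nu)<0$. Let $|t|<R_\nu$ be the largest disc on which the solution $z_\nu(t)$ through $z_\nu$ is defined with values in $B_{\rho_0}$. The radii $R_\nu$ are finite by \eqref{eq:radius}, and they tend to infinity because $Z(0)=0$. Since $Z$ is defined in a larger ball, the solution extends to the closed disc. By maximality, $\|z_\nu(t_\nu)\|=\rho_0$ for some $t_\nu$ with $|t_\nu|=R_\nu$.

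We have $|g(z_\nu)t_\nu|\le2/c_0$ by \eqref{eq:radius}. Proposition~\ref{pro:trap}(iii) then implies $\Real(g(z_\nu)t_\nu)>c_0$ for large $\nu$. As $g(z_\nu)<0$, we get
$$\Real(-t_\nu/|t_\nu|)\ge c_0^2/2.$$

Passing to a subsequence, we may assume that $-t_\nu/|t_\nu|\to\omega$ and that $z_\nu(t_\nu+t)$ converges, locally uniformly on $\Pi$ and near $t=0$, to a solution $\varphi$ with $\|\varphi(0)\|=\rho_0$. This solution never vanishes, so $\varphi(\Pi)\subset\hM(Z)$ by Proposition~\ref{pro:attractor}(ii) and closedness. In particular $\varphi$ is not constant, and $\varphi(\Pi)\subset B_{\rho_0}$ by the maximum principle.

The upper bound in \eqref{eq:decay} is \eqref{eq:radius} for the disc of center $t$ and radius $\ell(t)$. The lower bound holds because $\|\varphi'\|\le2\|\varphi\|^d$, which makes $\|\varphi\|^{1-d}$ a Lipschitz function.

Finally, as $\varepsilon\to0$, the vector fields $Z_\varepsilon(z)=\varepsilon^{-d}Z(\varepsilon z)$ converge to $X$, locally uniformly. If $z\in\hM(Z)$ has norm $\varepsilon$, then the backward orbit of $z/\varepsilon$ for the radial flow of $Z_\varepsilon$ stays in $\{\Delta\le\delta\}$. Hence every limit of such points $z/\varepsilon$ belongs to $\hM(X)$. This gives the last assertion.
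\end{proof}

\subsection{From flows to biholomorphisms}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
Take $C_F>0$ such that $\|DF^{-1}(z)\|\le1+C_F\|z\|^{d-1}$ near $0$, and put $C_1=2^{d-1}C_F/c_0$. Choose $p\ge2$ and an integer $N\ge d$ such that
$$p\,c_0^2/2\ge C_1+1,\qquad (N+1)w>p+1.$$
The germ $F$ is the time-one flow of a formal vector field of the form $X+O(\|z\|^{d+1})$ (see \cite[Theorem 3.17]{IY}). Let $Z$ be the $N$-jet of this formal vector field. Then
$$F^{-1}(z)-\exp(-Z)(z)=O(\|z\|^{N+1}).$$
Let $\varphi$, $\omega$ and $\ell$ be given by Proposition~\ref{pro:halfplane}, and put $a=\Real\omega$, so that $\ell(t+1)=\ell(t)+a$.

For $L$ large, let $\mathcal B$ be the set of holomorphic maps $u:\{\ell>L\}\to\C^{n+1}$ with $\|u\|\le\ell^{-p}$. It is convex, and it is compact for the topology of locally uniform convergence. Define
$$Tu(t)=F^{-1}\bigl(\varphi(t+1)+u(t+1)\bigr)-\varphi(t).$$
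By \eqref{eq:decay}, the segment joining $\varphi(t+1)$ and $\varphi(t+1)+u(t+1)$ lies in the ball of radius $2(c_0\ell(t))^{-w}$. Since $\varphi(t)=\exp(-Z)(\varphi(t+1))$, we obtain
$$\|Tu\|\le\Bigl(1+\frac{C_1}{\ell}\Bigr)(\ell+a)^{-p}+O\bigl(\ell^{-(N+1)w}\bigr)\le\ell^{-p}$$
if $L$ is large enough. So $T$ is a continuous map from $\mathcal B$ to itself. By the Schauder--Tychonoff theorem \cite{DS}, it has a fixed point $u$. The map $\psi=\varphi+u$ is bounded, tends to $0$ as $\ell\to\infty$, and satisfies
$$\psi(t+1)=F(\psi(t)).$$

Let $V=\{t:\ |\arg(t-t_1)|<\epsilon\}$, with $t_1>0$ large and $\epsilon>0$ small. On $\overline V$, the quantities $\ell(t)$ and $|t|$ are comparable and $\ell>L$. By \eqref{eq:decay}, on this set $\|\psi(t)\|$ is comparable to $|t|^{-w}$, and $\|u(t)\|/\|\varphi(t)\|\to0$ as $t\to\infty$. Thus all the limit points of $[\psi(t)]$ at infinity belong to $M$.

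It remains to see that $\psi$ is an injective immersion. We use that a bounded holomorphic function on a half-plane parallel to $\Pi$ vanishes identically if it vanishes on a progression $t+\N$. Indeed, such a progression does not satisfy Blaschke's condition.

If $\psi'(t)=0$, then $\psi'$ vanishes on $t+\N$. Since $\psi'$ is bounded on a smaller half-plane, $\psi$ would be constant, which is impossible.

If $\psi(t)=\psi(t+\tau)$ with $\tau\ne0$, the same holds at all the points of $t+\N$, so $\tau$ is a period of $\psi$. If $\ell(\tau)\ne0$, this forces $\psi\equiv0$. If $\ell(\tau)=0$, then $\psi$ is a bounded holomorphic function of $\exp(-2\pi\bar\omega t/|\tau|)$, so it tends to $0$ exponentially as $\ell\to\infty$. Both conclusions contradict the estimate for $\|\psi\|$ on $V$.

Therefore $\psi:\overline V\to\C^{n+1}\setminus\{0\}$ is a proper injective immersion, and $B=\psi(V)$ is a locally closed submanifold biholomorphic to a disc. As $V+1\subset V$, it is a stable manifold of $F$. The tangent of a convergent orbit is a characteristic direction \cite{Hak}, and $M$ contains none. Hence no orbit in $B$ has a tangent, and none is asymptotic to a formal curve.
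\end{proof}

\end{document}
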